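# $C^{1,\alpha}$ regularity for the $p$-Laplacian, uniformly up to $p=\infty$

Claude

*Autonomous unpublished manuscript*

## 1. Background and results

Write $D^2u[\xi]=\langle D^2u\,\xi,\xi\rangle$. For $2\le p\le\infty$ put
$$\mathcal N_pu=\frac1p\Delta u+\Big(1-\frac2p\Big)\frac{D^2u[Du]}{|Du|^2}.$$
Banerjee and Verma close their paper by asking about Neumann regularity for $|Du|^\beta\mathcal N_pu=f$. This family contains $\Delta_pu=p|Du|^{p-2}\mathcal N_pu$ and, at its endpoint, $\Delta_\infty u=|Du|^2\mathcal N_\infty u$. Its main regularity problems already arise in the interior, and they are the subject of this paper.

**Previously known results.**

* For fixed $p<\infty$, solutions are $C^{1,\alpha}$ with a small exponent depending on $p$. For $\Delta_p$ this is due to Ural'tseva, Uhlenbeck, Evans, Lewis, DiBenedetto and Tolksdorf. For general $\beta$ it is due to Attouchi–Ruosteenoja (2018), following Imbert–Silvestre (2013).
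* Infinity-harmonic functions in the plane are $C^1$ (Savin, 2005) and $C^{1,\alpha}$ (Evans–Savin, 2008). In higher dimensions they are everywhere differentiable (Evans–Smart, 2011).
* The *$C^{p'}$ conjecture* asserts that $\Delta_pu\in L^\infty$ implies $u\in C^{1,1/(p-1)}_{\rm loc}$ for $p>2$. Araújo–Teixeira–Urbano proved it in the plane (2017), and for special classes of solutions in higher dimensions (2018).

We say that a continuous function $u$ satisfies
$$|Du|^\beta|\mathcal N_pu|\le F\tag{1}$$
if $|D\phi|^\beta\mathcal N_p\phi\ge-F$ wherever a $C^2$ function $\phi$ touches $u$ from above with $D\phi\neq0$, and the same holds for $-u$.

**Theorem 1.** For each $n\ge2$ there are $\alpha_n\in(0,1)$ and $C_n$, depending only on $n$, with the following property. Let $2\le p\le\infty$ and $\beta\ge0$, and let $u$ satisfy (1) in $B_2\subset\mathbb R^n$. Then
$$\|u\|_{C^{1,\alpha}(B_{1/2})}\le\frac{C_n}{\alpha}\Big(\|u\|_{L^\infty(B_2)}+F^{\frac1{1+\beta}}\Big),\qquad \alpha=\min\Big\{\alpha_n,\frac1{1+\beta}\Big\}.$$

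The example $|x_1|^{1+1/(1+\beta)}$ shows that the exponent $1/(1+\beta)$ cannot be improved.

**Corollary 2.** In every dimension:

(a) Infinity-harmonic functions are locally $C^{1,\alpha_n}$, and $p$-harmonic functions obey the same estimate uniformly in $p\in[2,\infty]$. Viscosity solutions of $\Delta_\infty u=f$, with $f$ merely continuous, have locally Hölder continuous gradients.

(b) The $C^{p'}$ conjecture holds for every $p\ge1+1/\alpha_n$.

(c) Theorem 1 holds up to a flat boundary on which $u_\nu=0$ in the viscosity sense.

To my knowledge, the uniformity in $p$, the inhomogeneous endpoint and (b) are new for $n\ge3$. I have a vague recollection, which I could not check, of two 2026 announcements: the case $p=\infty$, $F=0$ (by OpenAI, using an anisotropic blow-up), and the $C^{p'}$ conjecture for $p$ near $2$. If that is accurate, priority for the homogeneous endpoint belongs there. Nothing below relies on either announcement.

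The exponent $\alpha_n$ is not explicit. I do not settle the $C^{p'}$ conjecture for the remaining bounded range of $p$, or treat nonzero Neumann data.

**Method.** We measure the failure of $u$ to be affine by the gap in Jensen's inequality. If Theorem 1 fails, a blow-up produces an entire solution of a limit equation for which this gap is extremal (Section 4). Section 3 shows that no such solution exists. The key point is that the diffusion direction of the limit equation is affine in the gradient. It therefore preserves barycentres, and the gap obeys a maximum principle.

This maximum principle is related to the concavity principles of Korevaar and Alvarez–Lasry–Lions, and to Lasry–Lions envelopes. The slope arguments adapt Crandall–Evans and Crandall–Evans–Gariepy.

We use standard tools from the Crandall–Ishii–Lions *User's guide*: stability, sup-convolutions, the theorem on sums, Jensen's lemma and Alexandrov's theorem. For fixed $p<\infty$ we also use two published results. Functions satisfying (1) with $F=0$ are weakly $p$-harmonic (Juutinen–Lindqvist–Manfredi, 2001). Such functions obey $[Du]_{C^\gamma(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}$, with $\gamma>0$ and $C$ depending on $n,p$.

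## 2. Preliminaries

**Lemma 3.** A function satisfying (1) is locally Lipschitz.

*Proof.* This is the Ishii–Lions argument. Suppose $|u|\le1$ on $\bar B_{2r}(x_0)$, where $r\le1/9$, and put $M=2/r^2$. Maximize
$$u(x)-u(y)-L\omega(s)-M|x-x_0|^2,\qquad s=|x-y|\le r,\quad |x-x_0|\le r,$$
with $\omega(s)=s^{1/2}$ or $\omega(s)=s-s^{3/2}$. For large $L$, a positive maximum is interior and has $s>0$. The two test gradients have norm at least $1$, and their angle $\theta$ satisfies $\theta^2\le CM(u(x)-u(y))/L^2$.

Apply the theorem on sums in orthonormal frames adapted to the two gradients, with the gradient directions oppositely oriented and the other vectors differing by at most $\theta$. This gives
$$-2F\le L\omega''(s)+CL\theta^2\omega'(s)/s+CM.$$
For $\omega=s^{1/2}$ this is impossible when $L$ is large, so $u\in C^{1/2}_{\rm loc}$. Then $\theta^2\le C's^{1/2}/L^2$, and it is also impossible for $\omega=s-s^{3/2}$. ∎

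Random vectors take finitely many values unless stated otherwise. Put
$$\sigma(Y)^2=\operatorname{Var}Y=E|Y-EY|^2,\qquad J(g,Y)=Eg(Y)-g(EY).$$
Adding an affine function to $g$ does not change $J$. Since an expectation lies in the convex hull of the range, we have:

**(R)** Any probability law on a set can be replaced by a finitely supported law on that set, preserving the integrals of finitely many given integrable functions.

**Lemma 4.** Let $g$ be continuous and $R\ge1$. Suppose $|J(g,Y)|\le M\sigma(Y)$ for all $Y$ with values in $\bar B_R(x)$. Then for $r\le R$, $g$ is within $Mr$ of an affine function on $\bar B_r(x)$. Its slope $P(x,r)$ satisfies
$$|P(x,r)-P(x,1)|\le CM(1+|\log r|),$$
$$|g(x+z)-g(x)-P(x,1)\cdot z|\le CM|z|\big(1+\big|\log|z|\big|\big)\qquad(|z|\le R).$$
If the hypothesis holds on the whole space, then also $|P(x,1)-P(0,1)|\le CM\log(2+|x|)$.

*Proof.* On $\bar B_r(x)$, the concave and convex envelopes satisfy $g^{\rm conc}-Mr\le g\le g^{\rm conv}+Mr$. An affine function separating the two outer functions is within $Mr$ of $g$. The slopes on nested balls of comparable radii differ by at most $CM$. Sum over dyadic radii. ∎

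## 3. A rigidity theorem

Let $a,b\ge0$ with $\max\{a,b\}=1$. On $\mathbb R\times\mathbb R^d$ consider
$$\mathcal Lh:=D^2h[(1,aD_yh)]+b\,\Delta_yh=0.\tag{2}$$

**Theorem 5.** No continuous entire viscosity solution $h(t,y)$ of (2) has both of the following properties.

**(Z)** $|J(h(t,\cdot),Y)|\le\sigma(Y)$ for all $t$ and $Y$.

**(E)** $J(h(1,\cdot),Y_*)=\sigma(Y_*)=1$ for some $Y_*$ with $EY_*=0$.

By Lemma 4, (Z) implies, locally uniformly in $t$,
$$|h(t,y)|\le C(1+|y|^{3/2}).\tag{3}$$

### 3.1 The contact inequality

Let $s(t)>0$ be affine with $s'=a$, let $\tau(t)>0$ be smooth, and let $\varepsilon\ge0$. Suppose $Y$ takes the values $y_1,\dots,y_k$ with probabilities $c_1,\dots,c_k$. Define
$$\Gamma(t,Y)=J(h(t,\cdot),Y)-\frac{\operatorname{Var}Y}{2s},\qquad \zeta=EY-y,\qquad v=\frac\zeta\tau,$$
$$G(t,y,Y)=Eh(t,Y)-h(t-\varepsilon,y)-\frac{\operatorname{Var}Y}{2s}-\frac{|\zeta|^2}{2\tau}.$$
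Property (Z) gives
$$\Gamma\le\frac s2-\frac{(\sigma(Y)-s)^2}{2s}.\tag{4}$$

**Lemma 6.** Let $h$ solve (2), and let $\Psi(t,y)$ and $\chi(t,c_1)$ be smooth. Suppose $G-\Psi+\chi$ has a local maximum in $(t,y,y_i,c_i)$, with all $c_i>0$. If $b>0$, assume $k\ge2$ and $y_1\ne y_2$. Then, with $v_0=v-D_y\Psi$,
$$\chi_{tt}+\frac{4b\,\chi_{c_1c_1}}{|y_1-y_2|^2}\le\frac{|aD_y\Psi-\tau'v|^2}{\tau}-\frac{\tau''|v|^2}2+D^2\Psi[(1,av_0)]+b\,\Delta_y\Psi.\tag{5}$$
When $b=0$, the terms containing $b$ are omitted.

*Proof.* Suppose first that $h\in C^2$. The first-order conditions are
$$D_yh(t,y_i)=v_i:=v+\frac{y_i-EY}{s},\qquad D_yh(t-\varepsilon,y)=v_0.$$
We take second derivatives along straight lines in the variables.

*Variation 0.* Take $\dot t=1$, $\dot y_i=av_i$ and $\dot y=av_0$. All the vectors $y_i-EY$ are dilated by the same factor as $s$, so $\operatorname{Var}Y/2s$ is affine along this line. Also $\dot\zeta=aD_y\Psi$. Hence the second derivative of $|\zeta|^2/2\tau$ equals the first two terms on the right of (5).

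If $b>0$, choose an orthonormal basis with $e_1=(y_1-y_2)/|y_1-y_2|$ and use $d$ more variations.

*Variation 1.* Take $\dot y=e_1$, $\dot y_i=-e_1$ for all $i$, and $\dot c_1=-\dot c_2=2/|y_1-y_2|$. Then $\zeta$ is constant. The second derivative of $-\operatorname{Var}Y/2s$ is $4/s$. It cancels the mixed term coming from $Eh(t,Y)$, which is $-2\sum_i\dot c_i\,v_i\cdot e_1=-4/s$.

*Variations $m=2,\dots,d$.* Translate $y$ and all the $y_i$ with velocity $e_m$. Then $\zeta$ and $\operatorname{Var}Y$ are constant.

Add the second derivative in Variation 0 to $b$ times those in the others. The sum is nonpositive. The Hessians of $h$ contribute
$$\sum_ic_i\,\mathcal Lh(t,y_i)-\mathcal Lh(t-\varepsilon,y)\ge0,\tag{6}$$
and the remaining terms give (5).

For a viscosity solution, make the maximum strict by a quartic perturbation. Replace $h$ by a local sup-convolution in $Eh(t,Y)$, and by a local inf-convolution in $h(t-\varepsilon,y)$. These are a subsolution and a supersolution, respectively. The resulting functional is semiconvex in all variables, being a supremum of functions bounded in $C^2$.

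By Jensen's lemma and Alexandrov's theorem, there are points tending to the original maximum at which all the convolutions are twice differentiable, the gradient of the functional is $o(1)$, and its Hessian is nonpositive. Repeat the computation there, using the actual $y$-gradients in Variation 0. Inequality (6) holds, and all other terms change by $o(1)$. ∎

### 3.2 Proof of Theorem 5 when $b>0$

Let $Y_*$ have $k$ values, and let $c_*>0$ be the probability of the first. Take $\varepsilon=0$, a small constant $\tau$, and
$$s=1+a(t-1),\qquad\Psi=\frac s2+\tau^2|y|^2,\qquad\chi=\frac1{100}\,e^{K(c_1-1-4(t-1)^2)}.$$
We choose $K$ below and then let $\tau\to0$.

Maximize $\Theta=G-\Psi+\chi$ over $|t-1|\le\frac12$, $y\in\mathbb R^d$, $y_1,\dots,y_k\in\mathbb R^d$ and probability vectors $c$. By (E), $\sup\Theta\ge\chi_*:=\chi(1,c_*)$. Lemma 4 gives
$$|h(t,y+\zeta)-h(t,y)|\le C|\zeta|\big(\log(2+|y|)+\big|\log|\zeta|\big|\big).$$
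Therefore, uniformly as $\tau\to0$,
$$\Theta\le\Gamma-\frac s2-\frac{|\zeta|^2}{4\tau}-\frac{\tau^2|y|^2}2+\chi+o(1).$$
Combining this with (4), for small $\tau$ every point with $\Theta\ge\chi_*$ satisfies
$$\chi\ge\tfrac12\chi_*,\quad c_1\ge\tfrac12c_*,\quad|t-1|<\tfrac12,\quad\sigma(Y)\le2,\quad J(h(t,\cdot),Y)\ge\tfrac15,\quad|\zeta|^2\le\tau,\quad\tau|y|\le1.$$
The supremum is attained. Indeed, by (3) and the variance bound, values whose probabilities tend to zero along a maximizing sequence contribute nothing to $EY$ or $Eh(t,Y)$ in the limit, and the variance is lower semicontinuous. At a maximizer, discard the values of probability zero.

We claim that some value, labelled $y_2$, satisfies $0<|y_2-y_1|\le D$, where $D$ is independent of $K$ and $\tau$. We have $E|Y-y_1|^2\le4+8/c_*$. If there were no such value, then
$$E|Y-y_1|^{3/2}\le CD^{-1/2},\qquad|EY-y_1|\le C/D.$$
By Lemma 4, $h(t,y_1+z)$ differs from an affine function by at most $C(|z|^{1/2}+|z|^{3/2})$. Thus $J\le CD^{-1/2}$, which is false for large $D$.

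Now apply (5). Its left side is at least $(4bK^2/D^2-8K)\chi$, which is at least $\chi_*/2$ for a large fixed $K$. Its right side is $O(\tau)$. This is a contradiction. ∎

### 3.3 Proof of Theorem 5 when $b=0$

Now $a=1$, and we take $s(t)=t$ and $\chi=0$. The equation is invariant under translations, addition of affine functions of $t$, the reflection $-h(-t,y)$, and the maps
$$h(t,y+tw)-w\cdot y-\tfrac12|w|^2t\ \ \text{(boost)},\qquad r^{-1}h(rt,ry)\ \ \text{(dilation)},\qquad W^{-2}h(t,Wy).$$
Boosts and dilations preserve (Z), and they preserve $\Gamma/t$ at corresponding configurations.

For $X=(t,y)$ and $X'=(t',y')$ with $t<t'$, define
$$S(X,X')=\frac{h(X')-h(X)}{t'-t}-\frac{|y'-y|^2}{2(t'-t)^2},\qquad H(X_0)=\limsup_{X,X'\to X_0}S(X,X').$$
Boosts and dilations preserve $S$. For smooth $h$ we have $H=h_t+\frac12|D_yh|^2$. In general $H$ might equal $-\infty$.

For $X_0=(t_0,z)$, the function
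$$m(t)=\max_y\Big\{h(t,y)-\frac{|y-z|^2}{2(t-t_0)}\Big\},\qquad t>t_0,\tag{7}$$
is finite and continuous by (3), and $m(t_0+)=h(X_0)$. It is convex, because $\mathcal L\big(\frac{|y-z|^2}{2(t-t_0)}+\psi(t)\big)=\psi''$. Hence
$$S^+(X_0,r):=\max_yS(X_0,(t_0+r,y))$$
is nondecreasing in $r$. It is also continuous in $X_0$, so $H(X_0)\le S^+(X_0,r)$. Together with the reflection and (3), this gives:

**(S)** If $H(X_0)>-\infty$, there are points $X^\pm_r$ at times $t_0\pm r$ with $S(X_0,X_r^+)\ge H(X_0)$ and $S(X_r^-,X_0)\ge H(X_0)$. They tend to $X_0$ as $r\to0$.

Put $\mathcal Q=[-1,3]\times\bar B_2$.

**Lemma 7 (finite slope gives flatness).** Assume (Z) and $H(0)>-\infty$, and let $\eta>0$. After subtracting an affine function of $t$, boosting and dilating, we have $|h|\le\eta$ on $\mathcal Q$.

*Proof.* Normalize $h(0)=H(0)=0$. Given a small $\delta>0$, we have $S\le\delta^2$ for all pairs near $0$. Write $X_r^\pm=\pm r(1,w^\pm)$. For small $r$, (S) gives
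$$\tfrac18|w^+-w^-|^2\le S(X_r^-,X_r^+)\le\delta^2.$$
Boost by $w^+$ and dilate by $r$. The two points become $(1,0)$ and $(-1,w)$ with $|w|\le3\delta$, and $h(1,0)\ge0\ge h(-1,w)$.

Since $rw^+\to0$, the bound $S\le\delta^2$ holds on $[-1,1]\times\bar B_1$ if $r$ is small. For $|t|\le\frac12$ and $|y|\le1$ it yields
$$-|y|^2-2\delta^2\le h(t,y)\le|y-w|^2+2\delta^2.$$
A further dilation by $\delta$ gives $|h|\le28\delta$ on $\mathcal Q$. ∎

**Lemma 8 (velocity bound).** Suppose $|h|\le\eta\le\frac1{100}$ on $\mathcal Q$. Fix $0<t\le2$, $|y|\le1$ and $\tau,\varepsilon\le1$. Then $G(t,y,\cdot)$ attains its maximum among $Y$ with values in $\bar B_2$. Every maximizer has values in the open ball $B_2$ and satisfies
$$|v|^2\le4\eta/t,\qquad|\zeta|\le2\sqrt{\eta\tau},\qquad|Y-EY|\le4\sqrt{\eta t}.$$

*Proof.* Existence follows from weak compactness and (R). Comparison with $Y\equiv y$ bounds $\zeta$.

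Mix the law of $Y$ with a small mass at an arbitrary point of $\bar B_2$. The first variation shows that every value of $Y$ maximizes
$$z\mapsto h(t,z)-\frac{|z-z_0|^2}{2t}\quad\text{on }\bar B_2,\qquad z_0=EY-tv.$$
Let $\pi$ be the projection of $z_0$ onto $\bar B_2$. Then
$$|Y-\pi|^2\le|Y-z_0|^2-|\pi-z_0|^2\le4\eta t.$$
Since $|EY|\le1.2$ and $2\sqrt{\eta t}<0.3$, both $\pi$ and the values of $Y$ are interior. Thus $\pi=z_0$ and $t|v|\le2\sqrt{\eta t}$. ∎

**Lemma 9 (flatness excludes extremal gaps).** There are $\eta,t_1>0$ such that (Z) and $|h|\le\eta$ on $\mathcal Q$ imply
$$\Gamma(t,Y)\le t\big(\tfrac14+|EY|^2\big)$$
whenever $0<t\le t_1$, $|Y|\le2$ and $|EY|\le1$.

*Proof.* Take $\varepsilon=0$, $\tau=t^{5/2}$ and $\Psi=t(\frac14+|y|^2)-100t^{3/2}$. It suffices to prove $G\le\Psi$ for $0<t\le t_1$, $|y|\le1$ and $|Y|\le2$.

For a maximizing $Y$, Lemma 8 gives $|v|\le t^{-1/2}$, so $|\zeta|\le t^2$. By (4) and Lemma 4,
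$$G\le\tfrac t2+C|\zeta|\big(1+\big|\log|\zeta|\big|\big)\le t$$
if $t_1$ is small. Require also $100\sqrt{t_1}\le\frac18$ and $2\eta\le t_1/8$. Then $G\le\Psi$ on $|y|=1$. On $t=t_1$ we have $G\le2\eta\le\Psi$. Finally, $\limsup_{t\to0}(G-\Psi)\le0$.

A positive supremum of $G-\Psi$ would therefore be an interior maximum. There $|v_0|\le3t^{-1/2}$, and (5) gives
$$0\le\frac{|2ty-\frac52t^{3/2}v|^2}{t^{5/2}}-75t^{-1/2}+4|v_0|+2t|v_0|^2\le(21-75+12+18)\,t^{-1/2}<0.$$
This is a contradiction. ∎

**Lemma 10 (extremal gaps reach a point of finite slope).** Assume (Z) and (E). Then there is $y_0$ with $H(0,y_0)>-\infty$, and there are $t_j\downarrow0$ and $Y_j$ such that $\max|Y_j-y_0|\to0$ and $\Gamma(t_j,Y_j)/t_j\to\frac12$.

*Proof.* **Step 1: $H(1,y_i)>-\infty$ at each value $y_i$ of $Y_*$.** By (4) and (E), $Y_*$ maximizes $E[h(1,Y)-|Y|^2/2]$ among mean-zero $Y$. Take a supporting plane at $0$ to the concave envelope of $h(1,y)-|y|^2/2$. It provides $z$ such that every $y_i$ maximizes $h(1,y)-|y-z|^2/2$.

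The function (7) with vertex $(0,z)$ is convex, hence Lipschitz near $t=1$. So for small $r$,
$$h(1-r,y_i)\le m(1-r)+\frac{|y_i-z|^2}{2(1-r)}\le h(1,y_i)+Cr.$$
Thus $H(1,y_i)\ge-C$.

**Step 2: normalization.** Put $\kappa=10^{-3}$ and $\eta=\kappa/20$. Replace $h$ by $W^{-2}h(t,Wy)$ and $Y_*$ by $Y_*/W$. This multiplies $\Gamma$, $S$ and $H$ by $W^{-2}$. By (3) and Step 1, for large $W$ we have:

* $|h|\le\eta$ on $\mathcal Q$, and $S^+(\cdot,1)\le\eta$ on $[-1,2]\times\bar B_2$;
* $|Y_*|<1$ and $H(1,Y_*)\ge-\eta$;
* $\Gamma(t,Y)\le Lt$, with equality at $(1,Y_*)$, where $L=\frac1{2W^2}\le\eta$.

**Step 3: the maximum principle.** For small $\theta>0$ take
$$\tau=\varepsilon=\theta^2,\qquad\Psi=Lt+\varepsilon\kappa\,(2|y|^2+\sqrt t).$$
Maximize $G-\Psi$ over $\theta\le t\le2$, $|y|\le1$ and $|Y|\le2$. Observe that
$$G=\Gamma(t,Y)+\varepsilon\,S\big((t-\varepsilon,y),(t,EY)\big)\le Lt+\varepsilon\eta.\tag{8}$$

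By (S), there is a random vector $V$, a function of $Y_*$, such that $|Y_*+\varepsilon V|<2$ and
$$h(1+\varepsilon,Y_*+\varepsilon V)\ge h(1,Y_*)+\tfrac\varepsilon2|V|^2-\varepsilon\eta.$$
Since $\operatorname{Var}(Y_*+\varepsilon V)\le(1+\varepsilon)(\operatorname{Var}Y_*+\varepsilon\operatorname{Var}V)$, we get
$$G(1+\varepsilon,0,Y_*+\varepsilon V)\ge L-\varepsilon\eta.$$
Hence $\max(G-\Psi)\ge-1.2\,\kappa\varepsilon$. On $|y|=1$ and on $t=2$, (8) gives $G-\Psi\le-1.3\,\kappa\varepsilon$.

At an interior maximum, (5) divided by $\varepsilon\kappa$, together with Lemma 8, would give
$$0\le16\kappa-\tfrac14t^{-3/2}+4|v_0|^2\le\frac{32\kappa+32\eta+256\kappa^2-\frac16}{t}<0.$$
So the maximum occurs at $t=\theta$. There, (8) and the lower bound on the maximum give
$$\Gamma(\theta,Y)\ge L\theta-2\theta^2,\qquad S\big((\theta-\theta^2,y),(\theta,EY)\big)\ge-1.$$
Let $\theta\to0$ along a sequence for which $y\to y_0$. By Lemma 8, the values of $Y$ also tend to $y_0$. Hence $H(0,y_0)\ge-1$. Undoing Step 2 proves the lemma. ∎

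To finish the proof of Theorem 5, take $y_0$ from Lemma 10 and translate it to $0$. Apply Lemma 7 with the $\eta$ of Lemma 9. The transformed configurations still tend to the origin and satisfy $\Gamma/t\to\frac12$. Lemma 9 gives $\limsup\Gamma/t\le\frac14$, a contradiction. ∎

## 4. Proof of Theorem 1

### 4.1 Flatness in long cylinders

If $\phi(x)=\lambda x_n+\eta f(x_n/\ell,x'/W)$, direct calculation gives
$$\frac{\ell^2}\eta\mathcal N_p\phi=\Big(1-\frac2p\Big)\frac{\lambda^2}{|D\phi|^2}\,D^2f\Big[\Big(1+\frac{\eta f_t}{\lambda\ell},\ \frac{\eta\ell}{\lambda W^2}D_yf\Big)\Big]+\frac1p\Big(f_{tt}+\frac{\ell^2}{W^2}\Delta_yf\Big).\tag{9}$$
For $P\ne0$, let $Q(P,\ell,W)$ be the closed cylinder centred at $0$ with axis parallel to $P$, half-length $\ell$ and radius $W$.

**Lemma 11.** Let $\rho=1/64$. There is $\mu=\mu(n)\in(0,\frac18)$ with the following property. Let $W\le\ell$, and let $u$ be continuous on $Q=Q(P,\ell,W)$ with $u(0)=0$. Suppose that:

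1. $|u-P\cdot x|\le\eta$ on $Q$;
2. on each cross-section of $Q$, $u$ is within $\mu\eta$ of an affine function;
3. $\eta\ell\le\mu|P|W^2$ and $\ell^2\le\mu pW^2$;
4. $|\mathcal N_pu|\le\mu\eta/\ell^2$ in the viscosity sense wherever $|Du|\ge|P|/2$.

Then there is $P'$ with $|P'-P|\le4\eta/W$ such that $|u-P'\cdot x|\le\rho\eta/4$ on $Q(P',\rho\ell,\rho W)$.

*Proof.* Rotate so that $P=\lambda e_n$ with $\lambda>0$, and write $u=\lambda x_n+\eta f(x_n/\ell,x'/W)$. Then $|f|\le1$ and $|f(t,y)-f(t,y')|\le2|y-y'|+2\mu$.

Put $K=\rho^{-2}$ and fix $|y_0|\le\frac12$. Let $l(t)$ be the affine function with $l(\pm1)=f(\pm1,y_0)$. If $2\mu\le1/K$, the functions
$$l(t)\pm\big(K|y-y_0|^2+(3-t^2)/K\big)$$
enclose $f$ on the boundary of $[-1,1]\times\bar B_1$. For these functions, the right side of (9) equals $\mp2/K+O(\mu)$. By hypothesis 4, they also enclose $f$ inside when $\mu$ is small. Thus $|f(t,y_0)-l(t)|\le3/K$.

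Using hypothesis 2 at $t=\pm1$ and $f(0)=0$, we obtain
$$|f-ct-w\cdot y-t\,w'\cdot y|\le8/K\quad\text{for }|y|\le\tfrac12,$$
with $|c|,|w|,|w'|\le2$. Hence $|f-ct-w\cdot y|\le16\rho^2=\rho/4$ for $|t|,|y|\le2\rho$.

Put $P'=P+\eta(w/W,c/\ell)$. The unit directions of $P$ and $P'$ differ by at most $8\mu W/\ell$. Therefore $Q(P',\rho\ell,\rho W)\subset Q(P,2\rho\ell,2\rho W)$. ∎

### 4.2 Choice of the blow-up

Normalize $|u|\le1$ and $F\le1$. For $\epsilon>0$ put
$$K=\sup_X\frac{(1-|EX|)^2\,|J(u,X)|}{\sigma(X)\,(\sigma(X)^\alpha+\epsilon)},$$
where $X$ ranges over nonconstant random vectors in $\bar B_1$. By Lemma 3, $K<\infty$.

**Claim.** There are $\alpha_n\in(0,1)$ and $K_n$ such that $K\le K_n$ whenever $0<\alpha\le\min\{\alpha_n,1/(1+\beta)\}$.

The Claim implies Theorem 1. Letting $\epsilon\to0$, the envelope argument of Lemma 4 shows that $u$ is within $16K_nr^{1+\alpha}$ of an affine function on every $B_r(x)\subset B_{3/4}$. Dyadic summation then gives the estimate.

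Suppose the Claim fails. Then there are $u_j,p_j,\beta_j,\epsilon_j,\alpha_j$ with
$$\alpha_j\to0,\qquad\alpha_j(1+\beta_j)\le1,\qquad K_j\to\infty.$$
We pass to subsequences freely. Choose $X_j$ whose quotient is at least $K_j/(1+1/j)$. After changing the sign of $u_j$ if necessary, $m_j=J(u_j,X_j)>0$. Put
$$x_j=EX_j,\quad r_j=\sigma(X_j),\quad R_j=\frac{1-|x_j|}{2r_j},\quad U_j(x)=\frac{u_j(x_j+r_jx)-u_j(x_j)}{m_j}.$$
The vector $Z_j=(X_j-x_j)/r_j$ has mean $0$, variance $1$ and $J(U_j,Z_j)=1$. The choice of $X_j$ gives
$$2\ge m_j\ge\tfrac12K_j(2R_j)^{-1-\alpha_j}\ge\tfrac12K_jr_j^{1+\alpha_j}.\tag{10}$$
Hence $R_j\to\infty$ and $|U_j|\le CR_j^{1+\alpha_j}$.

For $Z$ with values in $\Omega_j=(\bar B_1-x_j)/r_j$ and $|EZ|\le R_j$, the definition of $K_j$ gives
$$|J(U_j,Z)|\le\frac{1+1/j}{(1-|EZ|/2R_j)^2}\,\sigma(Z)\max\{1,\sigma(Z)^{\alpha_j}\}.\tag{11}$$
The prefactor is at most $8$. So Lemma 4 applies with $M=8R^{\alpha_j}$ on every ball of radius $R\ge1$ contained in $\bar B_{R_j}$.

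Let $P_j$ be the slope of $U_j$ on $B_1$ given by that lemma, and put $\Lambda_j=|P_j|$. Comparing with the slope on $B_{R_j}$ yields
$$\Lambda_j\le CR_j^{\alpha_j}\log R_j,\qquad\text{so}\qquad\Lambda_j^N/R_j\to0\ \text{ for every }N.\tag{12}$$

By (10), $U_j$ satisfies (1) with
$$F_j=r_j^{2+\beta_j}m_j^{-1-\beta_j}\le(2/K_j)^{1+\beta_j}R_j^{-1+\alpha_j(1+\beta_j)}.$$
Thus $|\mathcal N_{p_j}U_j|\le o(1)$ wherever $|DU_j|\ge c$, for each fixed $c>0$. If $\Lambda_j\to\infty$, we have more precisely
$$|\mathcal N_{p_j}U_j|\le o(\Lambda_j^{-12})\quad\text{wherever }|DU_j|\ge\Lambda_j/4.\tag{13}$$
This is immediate when $\beta_j\ge12$, and follows from (12) when $\beta_j<12$.

By Lemma 4, $w_j=U_j-P_j\cdot x$ converges locally uniformly to a function $w$ that is $O(|x|\log|x|)$ at infinity.

We check that the gap survives in the limit. For $z\in\Omega_j$ with $|z|\ge1$, apply (11) to the vector equal to $z$ with probability $1/|z|$ and to $0$ otherwise. This gives $|w_j(z)|\le C|z|^{7/4}$. Since $E|Z_j|^2=1$, both $Z_j$ and $w_j(Z_j)$ are uniformly integrable. Taking a weak limit and using (R), we find $Z_*$ with
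$$EZ_*=0,\qquad\sigma(Z_*)\le1,\qquad J(w,Z_*)=1.\tag{14}$$

**Case A: $p_j\to p<\infty$.** If $P_j\to P$, then $w+P\cdot x$ is $p$-harmonic. If $\Lambda_j\to\infty$ and $P_j/\Lambda_j\to e$, then $\Delta w+(p-2)D^2w[e]=0$. In either case, the interior $C^{1,\gamma}$ estimate on large balls shows that $w$ is affine. This contradicts (14).

**Case B: $p_j\to\infty$ and $P_j\to P$.** Then $w+P\cdot x$ is infinity-harmonic. So $h(t,y)=w(y)+P\cdot y$ solves (2) with $d=n$, $a=1$ and $b=0$. By (11) and (14) it satisfies (Z) and (E), contradicting Theorem 5.

### 4.3 Case C: $p_j\to\infty$ and $\Lambda_j\to\infty$

We drop the index $j$ where convenient. Rotate so that $P_j=\Lambda e_n$, and put $\ell=\min\{\Lambda,\sqrt p\}\to\infty$.

**Step 1: boundedness on long cylinders.** Fix $R\ge1$, then a large $W=W(n,R)$, and then take $j$ large. For $i\ge0$ define
$$\ell_i=2R\ell\rho^{-i},\qquad\eta_i=\frac{16W}\mu\Big(\frac4\rho\Big)^i,\qquad W_i=\max\Big\{W\rho^{-i},\Big(\frac{2\eta_i\ell_i}{\mu\Lambda}\Big)^{1/2}\Big\}.$$
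If $W\ge64R/\mu^2$, then
$$W_0=W,\qquad W_i\le\rho W_{i+1},\qquad W_i\le(2/\rho)^iW.$$
Let $k$ be the first index with $\eta_k/\ell_k\ge\sqrt\Lambda$. Then $k\geq1$ and $4^k=O(\Lambda^{3/2})$. Since $\rho=4^{-3}$, we get $\ell_k\le\Lambda^6$. For $i\le k$ we have $\eta_i/\ell_i\le4^{1+i-k}\sqrt\Lambda$, and hence $W_i\le\ell_i$. By (12), all sets used below lie in $B_{R_j}$.

We construct $P^k,\dots,P^0$ with $|P^i|\ge\Lambda/2$ and
$$|U_j-P^i\cdot x|\le\eta_i\quad\text{on }Q(P^i,\ell_i,W_i).\tag{15}$$
Take $P^k$ to be the slope on $B_{2\ell_k}$. By Lemma 4, the error is at most $16(2\ell_k)^{1+\alpha}\le\eta_k$, and $|P^k-\Lambda e_n|=O(\Lambda^{6\alpha}\log\Lambda)=o(\Lambda)$.

To pass from $i$ to $i-1$, apply Lemma 11. Hypothesis 2 holds by Lemma 4, since for large $j$
$$8W_i^{1+\alpha}\le16W(4/\rho)^i=\mu\eta_i.$$
Hypothesis 3 follows from the definition of $W_i$ and from $\ell^2\le p$. Hypothesis 4 follows from (13). The total change of slope is at most
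$$\sum_{i\le k}4\eta_i/W_i\le4\sum_{i\le k}(\Lambda\eta_i/\ell_i)^{1/2}=O(\Lambda^{3/4}).$$
So $|P^i|\ge\Lambda/2$ throughout, and (15) follows.

The last cylinder contains $B_W$, so Lemma 4 gives $|P^0-\Lambda e_n|\le C(n)\log W$. Since $\ell\le\Lambda$, this cylinder contains $\{|x'|\le R,\ |x_n|\le R\ell\}$ provided $W\ge R+C(n)R\log W$. On that set,
$$|U_j-P^0_nx_n|\le C_R.$$
Let $\lambda=\lambda_j$ be the value of $P^0_n$ obtained for $R=1$, so that $|\lambda-\Lambda|\le C$. Evaluating at $\ell e_n$ shows that the value for any other $R$ differs from $\lambda$ by at most $C_R/\ell$. Therefore
$$h_j(t,y)=U_j(y,\ell t)-\lambda\ell t$$
is bounded on each compact subset of $\mathbb R\times\mathbb R^{n-1}$, uniformly for large $j$.

**Step 2: compactness.** Let $a=\lim\ell/\lambda$ and $b=\lim\ell^2/p$. Then $\max\{a,b\}=1$. By (9) with $\eta=W=1$, and by (13), the viscosity inequalities for $h_j$ converge to (2), uniformly on test functions bounded in $C^2$.

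Lemma 4 gives local equicontinuity in $y$. Given $(t_0,y_0)$ in a compact set and $\gamma>0$, choose $A$ large and then $N$ large. On the boundary of $\{0\le t-t_0\le1,\ |y-y_0|\le1\}$, the function $h_j$ then lies between
$$h_j(t_0,y_0)\pm\Big(\gamma+A|y-y_0|^2+N\big(2(t-t_0)-(t-t_0)^2\big)\Big).$$
The operator $\mathcal L$ is at most $-2N+C(A)$ on the upper function and at least $2N-C(A)$ on the lower one. So for large $j$ the bounds also hold inside. This gives equicontinuity in $t$. Hence $h_j$ converges locally uniformly to an entire solution $h$ of (2).

**Step 3: contradiction.** Since $\ell/R_j\to0$, (11) shows that $h$ satisfies (Z). Moreover,
$$h_j(x_n/\ell,x')=w_j(x)+(\Lambda-\lambda)x_n.$$
Thus $h(0,x')$ differs from $w(x)$ by a linear function. Let $Y_*$ consist of the first $n-1$ components of $Z_*$. By (14), $J(h(0,\cdot),Y_*)=1$ and $\sigma(Y_*)\le1$, and (Z) forces $\sigma(Y_*)=1$. After a translation in $t$, $h$ satisfies (E), contradicting Theorem 5.

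This proves the Claim and Theorem 1. ∎

## 5. Proof of Corollary 2

(a) Apply Theorem 1 with $\beta=F=0$. For $\Delta_\infty u=f$, take $p=\infty$ and $\beta=2$.

(b) Let $u$ be a weak solution of $\Delta_pu=f\in L^\infty$; such a solution is continuous. Suppose $\phi$ touches $u$ strictly from above at a point where $\Delta_p\phi<-\|f\|_\infty$. Weak comparison of $u$ with $\phi-\epsilon$ on a small ball gives a contradiction. The same argument applies to $-u$.

So (1) holds with $\beta=p-2$ and $F=\|f\|_\infty/p$. When $p\ge1+1/\alpha_n$, the exponent in Theorem 1 is exactly $1/(p-1)$.

(c) Take the domain to be $\{x_n>0\}$. The Neumann condition implies that a test function touching $u$ from above at a boundary point with $\phi_{x_n}<0$ satisfies the differential inequality. We check that the even extension of $u$ satisfies (1). Let $\phi$ touch it from above at $x_0\in\{x_n=0\}$, with $D\phi(x_0)\ne0$.

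If $\phi_{x_n}(x_0)\ne0$, reflect $\phi$ if necessary so that this derivative is negative. The inequality follows.

If $\phi_{x_n}(x_0)=0$, replace $\phi$ by its even part in $x_n$. This changes neither $D\phi(x_0)$ nor $\mathcal N_p\phi(x_0)$. Make the contact strict, test with $\phi-\epsilon x_n$ on the closed half-ball, and let $\epsilon\to0$.

The same argument applies to $-u$, so Theorem 1 applies to the extension. ∎
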